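\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{N-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}

\title[Pulled fronts in high dimensions]{The high dimensional reaction-diffusion system with a pulled front and no comparison principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the invasion of the unstable state $u=0$ in the system $u_t-D\Delta u=f(u)$ on $\R^N$, without any monotone or gradient structure. Let $U$ be a pulled front with speed $c$ and decay rate $\eta$. On the line, the work of Avery and Scheel and of Avery shows that marginal spectral stability of $U$ implies its selection by an open set of steep initial data. We prove this selection principle in every dimension $N\ge2$. For an open set of initial data, which contains compactly supported functions and imposes no symmetry,
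\[
\lim_{t\to\infty}\sup_{x\ne0}\Big|u(t,x)-U\Big(|x|-ct+\frac{N+2}{2\eta}\log t-h_\infty\Big(\frac x{|x|}\Big)\Big)\Big|=0,
\]
where $h_\infty$ is a continuous function on the sphere. The hypotheses persist under perturbations of $f$, and we verify them for a weakly coupled predator--prey system.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Background}

This paper is concerned with the system
\begin{equation}\label{main}
u_t-D\Delta u=f(u),\qquad x\in\R^N,\quad u(t,x)\in\R^m,
\end{equation}
where $N\ge2$, $m\ge1$, $D$ is a diagonal matrix with positive diagonal entries, $f\in C^2(\R^m;\R^m)$ and $f(0)=0$. The state $u=0$ is unstable, and we ask how a localized disturbance of it spreads. An invasion front is called \emph{pulled} if it moves at the speed predicted by the linearization at $0$.

The answer is well understood for the Fisher--KPP equation $u_t-\Delta u=u-u^2$. Bramson \cite{Br} showed that on the line the front lies at $2t-\frac32\log t+O(1)$. G\"artner \cite{Ga} showed that in $\R^N$ the coefficient $\frac32$ becomes $\frac{N+2}2$. Convergence of the profile was obtained by Ducrot \cite{Du} and, in the following form, by Roquejoffre, Rossi and Roussier-Michon.

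\begin{theoremA}[\cite{RRR}]
Let $u$ solve the Fisher--KPP equation in $\R^N$ with $\mathbf 1_{B_{R_1}}\le u(0,\cdot)\le\mathbf 1_{B_{R_2}}$, where $0<R_1<R_2$, and let $U$ be the front of speed $2$. There is a Lipschitz function $h_\infty$ on $\Sp$ such that
\[
u(t,x)-U\Big(|x|-2t+\frac{N+2}2\log t-h_\infty\Big(\frac{x}{|x|}\Big)\Big)\to0\quad\text{uniformly as }t\to\infty.
\]
\end{theoremA}

These results rest on the maximum principle or on branching Brownian motion, and neither tool is available for most systems. The \emph{marginal stability conjecture} \cite{DL,EvS} asserts that this does not matter: a front whose spectrum is marginally stable should be selected by localized data, with a universal logarithmic delay. On the line the conjecture was proved by Avery and Scheel \cite{AS} for scalar equations of higher order, and by Avery \cite{Av} for systems. They find an open set of data, including data that vanish for large $x$, whose solutions stay close to a translate of $U(x-ct+\frac3{2\eta}\log t)$. We refer to \cite{AHS} for a survey and to \cite{ACR} for pushed pattern-forming fronts.

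These selection theorems are one-dimensional. In higher dimensions, de Rijk and van Winden \cite{RW} recently proved the stability of planar bistable fronts of systems, where the one-dimensional linearization has a spectral gap. For predator--prey systems in $\R^N$, spreading speeds were determined in \cite{DGM}. To our knowledge, the selection of pulled fronts for general systems in dimension $N\ge2$, and with it G\"artner's coefficient, has remained open. We settle this problem here.

A logarithmic shift also arises in the radial free boundary problem studied by Cao, Cui, Tang and Zhang \cite{CCTZ}. Building on \cite{DMZ}, they absorb the geometric term $(N-1)/|x|$ by perturbing the speed of the one-dimensional wave. The derivative of that speed fixes a coefficient $c_N$ for which the frame $ct-c_N\log t$ leaves only errors that are integrable in time. They then show that the limits of the solution in this frame are planar waves.

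We also identify limits in a logarithmic frame, but two steps of their argument use comparison, which is not available here. In place of upper and lower solutions we use a reflection identity (Lemma \ref{reflect}). It shows that whatever happens at the front changes the weighted leading edge by a bounded amount only. In place of sliding we prove a rigidity theorem for solutions defined for all negative time (Proposition \ref{rigid}).

Some further ideas come from earlier work. The description of the leading edge by a Dirichlet heat equation, whose slope at the boundary determines the shift, is due to \cite{EvS,HNRR,NRR}. That angular diffusion has only a finite total effect on an expanding front is used in \cite{RRR,RR}. Our initial data, a front with a Gaussian tail, are modelled on those of \cite{AS}.

\subsection{Main results and arrangement}

Put $A=f'(0)$. Given $c,\eta>0$ and $\xi=(\xi_1,\xi')\in\R\times\R^{N-1}$, define
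\[
M(\xi)=\big((i\xi_1-\eta)^2-|\xi'|^2\big)D+c(i\xi_1-\eta)I+A,
\qquad \omega_\beta(z)=1+e^{\beta\eta z}.
\]
We assume that $c$ and $\eta$ can be chosen so that the following hold.

\begin{itemize}
\item[\textbf{(H1)}] \emph{Linear spreading speed.} The number $0$ is an algebraically simple eigenvalue of $M(0)$, and its continuation satisfies $\lambda_0(\xi_1,0)=-a\xi_1^2+O(|\xi_1|^3)$ with $a>0$. Apart from this eigenvalue at $\xi=0$, all eigenvalues of $M(\xi)$, $\xi\in\R^N$, have negative real part.

\item[\textbf{(H2)}] \emph{A generic front with a stable wake.} There is a solution of $DU''+cU'+f(U)=0$ on $\R$ with
\[
U(-\infty)=u_-,\qquad e^{\eta z}U(z)=zp+O(1)\quad\text{as }z\to+\infty,
\]
where $p$ spans $\ker M(0)$ and $f(u_-)=0$. For every $k\ge0$, the eigenvalues of $f'(u_-)-kD$ have negative real part.

\item[\textbf{(H3)}] \emph{No unstable eigenvalue and no resonance.} Let $L=D\partial_z^2+c\partial_z+f'(U)$. If $k\ge0$, $\re\lambda\ge0$, $(L-kD)\varphi=\lambda\varphi$ and $\omega_1\varphi$ is bounded on $\R$, then $\varphi=0$.
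\end{itemize}

With $\xi'=0$ in (H1) and $k=0$ in (H3), these correspond to the one-dimensional hypotheses of \cite{Av}. The remaining cases exclude transverse instabilities. They follow from the one-dimensional ones when $D$ is a multiple of the identity.

Set
\begin{equation}\label{frame}
c_N=\frac{N+2}{2\eta},\qquad R(t)=ct-c_N\log t.
\end{equation}
At time $t$ we write $x=(R(t)+z)\theta$ with $z\ge-R(t)$ and $\theta\in\Sp$. As \eqref{main} is autonomous, we may prescribe the initial datum at a large time $T$.

\begin{theorem}[\underline{Global existence and stability}]\label{th1}
Assume {\rm(H1)--(H3)}. Let $h_0$ be a Lipschitz function on $\Sp$ and let $\delta>0$. There exist $\eps>0$ and $T_*>1$ with the following property. If $T\ge T_*$ and the continuous function $u_0$ satisfies
\begin{equation}\label{data}
\Big|u_0\big((R(T)+z)\theta\big)-U(z-h_0(\theta))\,e^{-z_+^2/(4aT)}\Big|
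\le\eps(1+z_+)\,e^{-(\eta+2/\sqrt T)z_+}
\end{equation}
for all $z\ge-R(T)$ and $\theta\in\Sp$, then the solution of \eqref{main} with $u(T,\cdot)=u_0$ exists for all $t\ge T$, and
\[
\big|u(t,x)-U\big(|x|-R(t)-h_0(x/|x|)\big)\big|\le\delta\quad\text{for }t\ge T,\ x\ne0.
\]
\end{theorem}

\begin{theorem}[\underline{Precise propagation profile}]\label{th2}
In Theorem \ref{th1}, $\eps$ and $T_*$ can be chosen so that for each such solution there is $h_\infty\in C(\Sp)$ with $\|h_\infty-h_0\|_\infty\le\delta$ and
\[
\lim_{t\to\infty}\sup_{x\neq0}\Big|u(t,x)-U\Big(|x|-ct+\frac{N+2}{2\eta}\log t-h_\infty\Big(\frac x{|x|}\Big)\Big)\Big|=0.
\]
\end{theorem}

The hypotheses are open, and they hold for systems that have no comparison principle.

\begin{proposition}[\underline{Robustness}]\label{robust}
Let $f_\mu(u)$ be smooth in $(\mu,u)$, where $\mu$ is a finite dimensional parameter, and let $f_\mu(0)=0$. If {\rm(H1)--(H3)} hold for $f_0$, then they hold for $f_\mu$ when $|\mu|$ is small, with $(c,\eta,U)$ close to the unperturbed triple.
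\end{proposition}

\begin{corollary}[\underline{Predator and prey}]\label{pp}
Let $r>0$ and $0<d<2+r$. For small $\mu_1,\mu_2>0$ the system
\begin{equation}\label{ppsys}
\begin{cases}
\partial_tu_1-\Delta u_1=u_1(1-u_1-\mu_1u_2),\\
\partial_tu_2-d\Delta u_2=(1-u_2)(\mu_2u_1-ru_2),
\end{cases}
\end{equation}
in which $u_1$ is the density of the predator and $1-u_2$ that of the prey, satisfies {\rm(H1)--(H3)} with $c=2$ and $\eta=1$. Hence Theorems \ref{th1} and \ref{th2} hold for it with $R(t)=2t-\frac{N+2}2\log t$.
\end{corollary}

\begin{remark}
Condition \eqref{data} defines a ball in a weighted supremum norm. Its radius does not depend on $T$, and no angular regularity of the perturbation is required. For large $T$ its interior contains compactly supported functions: cut off the centre of the ball at $z=K\sqrt T$ with $K$ large, and make it equal to $u_-$ near the origin. Since $h_0$ is arbitrary, $h_\infty$ is in general not constant.

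Like the results of \cite{AS,Av}, and unlike Theorem A, our theorems concern an open set of data and not all data. Some restriction is necessary, since one system can have several selected pulled fronts \cite{AHS2}.
\end{remark}

Section 2 contains the linear estimates and the reflection identity, and Section 3 the rigidity theorem. In Section 4.1 we explain the value of $c_N$ and introduce a scalar model for the leading edge. Sections 4.2 and 4.3 compare the solution with this model, and Section 4.4 completes the proofs of Theorems \ref{th1} and \ref{th2}. Proposition \ref{robust} and Corollary \ref{pp} are proved in Section 5. Hypotheses (H1)--(H3) are in force throughout Sections 2--4.

\section{Basic results}

\subsection{The fundamental solution in the leading edge}

Let $p^*$ be the left null vector of $M(0)$ with $p^*\cdot p=1$, and let $P\phi=(p^*\cdot\phi)p$. By (H1), $0=\partial_{\xi_1}\lambda_0(0)=i\,p^*\cdot(cI-2\eta D)p$. Moreover, $\lambda_0$ is an analytic function of $(\xi_1,|\xi'|^2)$, whose derivative in the second variable at the origin is $-p^*\cdot Dp$. Hence
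\begin{equation}\label{b}
b:=p^*\cdot Dp=\frac c{2\eta},\qquad \lambda_0(\xi)=-a\xi_1^2-b|\xi'|^2+O(|\xi|^3).
\end{equation}

Let $\mathcal M$ be the differential operator with symbol $M$. If $w_t=D\Delta w+c\partial_1w+Aw+\tilde F$, then $V=e^{\eta x_1}w$ solves
\begin{equation}\label{edge}
V_t=\mathcal MV+F,\qquad F=e^{\eta x_1}\tilde F.
\end{equation}
The fundamental solution $E(\tau,x)$ of \eqref{edge} is the inverse Fourier transform of $e^{\tau M(\xi)}$. We compare it with $\Gamma P$, where $\Gamma(\tau,x)=\Gamma_1(\tau,x_1)\Gamma'(\tau,x')$ and
\[
\Gamma_1(\tau,x_1)=\frac{e^{-x_1^2/(4a\tau)}}{(4\pi a\tau)^{1/2}},\qquad
\Gamma'(\tau,x')=\frac{e^{-|x'|^2/(4b\tau)}}{(4\pi b\tau)^{(N-1)/2}}.
\]

\begin{lemma}\label{kernel}
For every $\sigma>0$ there is $C$ such that
\begin{align*}
|E(\tau,x)|&\le C\tau^{-N/2}e^{-\sigma|x|/\sqrt\tau}&&\text{for }\tau>0,\\
|\partial_1^j(E-\Gamma P)(\tau,x)|&\le C\tau^{-(N+1+j)/2}e^{-\sigma|x|/\sqrt\tau}&&\text{for }\tau\ge1,\ j=0,1.
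\end{align*}
\end{lemma}

\begin{proof}
Extend $M$ to $\mathbb C^N$ as a polynomial. The Fourier transform of $\tau^{N/2}E(\tau,\sqrt\tau\,x)$ is $S_\tau(\zeta)=e^{\tau M(\zeta/\sqrt\tau)}$. It suffices to find $\kappa_0>0$ such that, for $|\operatorname{Im}\zeta|\le\sigma$,
\begin{equation}\label{symbol}
\begin{aligned}
|S_\tau(\zeta)|&\le Ce^{-\kappa_0|\re\zeta|^2}&&(\tau>0),\\
|S_\tau(\zeta)-e^{-a\zeta_1^2-b\zeta'\cdot\zeta'}P|&\le C\tau^{-1/2}e^{-\kappa_0|\re\zeta|^2}&&(\tau\ge1).
\end{aligned}
\end{equation}
Indeed, the lemma then follows by moving the contour of the inverse transform to $\R^N+i\sigma x/|x|$.

For bounded $\tau$ we have $\tau M(\zeta/\sqrt\tau)=-|\re\zeta|^2D+O(1+|\zeta|)$, which gives \eqref{symbol}. Let $\tau$ be large, so that $\xi=\zeta/\sqrt\tau$ has a small imaginary part, and fix a small $\delta_0>0$.

If $|\re\xi|\ge\delta_0$, then $|e^{\tau M(\xi)}|\le Ce^{-2\kappa_0\tau|\re\xi|^2}$ for some $\kappa_0>0$. This follows from (H1) on compact sets and from the term $-|\re\xi|^2D$ at infinity. The Gaussian obeys the same bound, and \eqref{symbol} follows because $\tau|\re\xi|^2\ge\delta_0^2\tau$.

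If $|\re\xi|\le\delta_0$, then
\[
e^{\tau M(\xi)}=e^{\tau\lambda_0(\xi)}\big(P+O(|\xi|)\big)+O(e^{-\kappa_1\tau})
\]
for some $\kappa_1>0$. By \eqref{b}, $\tau\lambda_0(\xi)=-a\zeta_1^2-b\zeta'\cdot\zeta'+O(|\zeta|^3/\sqrt\tau)$. Since $|\zeta|\le2\delta_0\sqrt\tau$, this again gives \eqref{symbol}, after decreasing $\kappa_0$.
\end{proof}

By (H2), the symbol $f'(u_-)-|\xi|^2D$ has no critical eigenvalue. The same argument therefore gives, for some $\kappa_1>0$,
\begin{equation}\label{wake}
\big\|e^{\tau(D\Delta+c\partial_1+f'(u_-))}\big\|_{L^\infty\to L^\infty}\le Ce^{-\kappa_1\tau}.
\end{equation}
In particular, a solution of $w_t=D\Delta w+c\partial_1w+f'(u_-)w$ that is bounded for $t\le0$ vanishes identically.

\subsection{A reflection identity}

A persistent source near $x_1=0$ can make a solution of \eqref{edge} as large as $\sqrt t$. The next lemma shows that its effect on the odd part of the solution stays bounded. We shall apply it to functions that vanish behind the front, for which the odd part determines the function. Let $e_1$ be the first unit vector, and put
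\begin{align*}
E^\circ(\tau,z,y)&=E(\tau,ze_1-y)-E(\tau,-ze_1-y),\\
\Gamma^\circ(\tau,z,y_1)&=\Gamma_1(\tau,z-y_1)-\Gamma_1(\tau,z+y_1).
\end{align*}
For $z\ge0$ we have
\begin{equation}\label{dirichlet}
|\Gamma^\circ(\tau,z,y_1)|=\Gamma_1(\tau,z-|y_1|)\big(1-e^{-z|y_1|/(a\tau)}\big)\le\frac{z|y_1|}{a\tau}\,\Gamma_1(\tau,z-|y_1|).
\end{equation}

\begin{lemma}\label{reflect}
Let $V$ be a bounded solution of \eqref{edge} on $[s,t]\times\R^N$, with
\[
|F(t',y)|\le K\big(1+(t'-s)^{-1/2}\big)e^{-\eta|y_1|/4}.
\]
Then, for $z\ge0$ and $\tau=t-s$,
\[
\Big|V(t,ze_1)-V(t,-ze_1)-\int_{\R^N}E^\circ(\tau,z,y)V(s,y)\,dy\Big|\le CK\big(e^{-z/\sqrt\tau}+e^{-\eta z/32}\big),
\]
where $C$ is independent of $\tau$. Moreover, $\int_{\R^N}|E^\circ(\tau,z,y)|\,dy\le Cz/\sqrt\tau$ for $\tau\ge1$.
\end{lemma}

\begin{proof}
The last assertion follows from $\|\partial_1E(\tau,\cdot)\|_{L^1}\le C\tau^{-1/2}$. We claim that for $\tau'\ge1$,
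\begin{equation}\label{odd}
\int_{\R^{N-1}}|E^\circ(\tau',z,y)|\,dy'\le Cz(1+|y_1|)\,\tau'^{-3/2}e^{-4(z-|y_1|)_+/\sqrt{\tau'}}.
\end{equation}
For the part $\Gamma P$ of $E$ this follows from \eqref{dirichlet}. For the part $E-\Gamma P$ we use Lemma \ref{kernel} with $\sigma=8$. If $z\le\sqrt{\tau'}$, we take $j=1$ and apply the mean value theorem. If $z\ge\sqrt{\tau'}$, we take $j=0$, estimate the two terms separately, and use $\tau'^{-1}\le z\tau'^{-3/2}$. This proves \eqref{odd}.

Put $J(\tau')=\int|E^\circ(\tau',z,y)|e^{-\eta|y_1|/4}\,dy$. Splitting the integral at $|y_1|=z/2$, we get
\[
J(\tau')\le Cz\,\tau'^{-3/2}\big(e^{-2z/\sqrt{\tau'}}+e^{-\eta z/16}\big)\quad\text{for }\tau'\ge1.
\]
For $\tau'\le1$, Lemma \ref{kernel} gives $J(\tau')\le Ce^{-\eta z/4}$. Since $\int_0^\infty z\tau'^{-3/2}e^{-z/\sqrt{\tau'}}d\tau'=2$ for $z>0$, it follows that
\[
\sup_{0<\tau'\le\tau}J(\tau')+\int_0^\tau J(\tau')\,d\tau'\le C\big(e^{-z/\sqrt\tau}+e^{-\eta z/32}\big).
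\]
By Duhamel's formula, the quantity to be estimated is at most
\[
K\int_s^t\big(1+(t'-s)^{-1/2}\big)J(t-t')\,dt'.
\]
We use the supremum of $J$ for $t'\le s+1$ and its integral for $t'\ge s+1$.
\end{proof}

From now on $\chi$ is a fixed smooth function with $0\le\chi\le1$, $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. In Lemma \ref{half} and Section 3, the functions $U$ and $\omega_\beta$ are evaluated at $x_1$.

\begin{lemma}\label{half}
Let $w$ solve $w_t=D\Delta w+c\partial_1w+B(t,x)w$ on $(-\infty,t_0]\times\R^N$, where $|B|\le B_0$, and $|B-A|\le B_0e^{-3\eta x_1/4}$ for $x_1\ge0$. If $\omega_1w$ is bounded, then
\[
\sup\omega_1|w|\le C\sup\omega_{1/2}|w|,
\]
where $C$ depends on $B_0$ but not on $w$ or $t_0$.
\end{lemma}

\begin{proof}
Let $K=\sup\omega_{1/2}|w|$. Interior $L^p$ estimates give $|\nabla w|\le CK$. The bounded function $V=\chi(x_1)e^{\eta x_1}w$ solves \eqref{edge} with
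\[
F=e^{\eta x_1}\big[\chi(B-A)w-2\chi'D\partial_1w-\chi''Dw-c\chi'w\big],
\]
so $|F|\le CKe^{-\eta|x_1|/4}$. Also $V=0$ for $x_1\le0$. Lemma \ref{reflect} and translation in $x'$ give
\[
|V(t,z,x')|\le CK+Cz\tau^{-1/2}\sup|V|\quad\text{for all }z\ge0,\ \tau\ge1.
\]
Letting $\tau\to\infty$ proves the estimate for $x_1\ge1$. For $x_1\le1$ it is obvious.
\end{proof}

\section{Solutions defined for all negative time}

In this section we show that the front is isolated among the solutions which exist for all $t\le0$ and have the same leading tail. We begin with the linearized equation
\begin{equation}\label{lin}
w_t=D\Delta w+c\partial_1w+f'(U)w.
\end{equation}

\subsection{The linearized equation}

\begin{lemma}\label{entire}
Let $\lambda\ge0$. If $w$ solves \eqref{lin} on $\R\times\R^N$ and $\omega_1|w|\le Ce^{\lambda t}$, then $w=0$.
\end{lemma}

\begin{proof}
Let $X$ be the space of $\varphi:\R\to\mathbb C^m$ for which $\omega_1\varphi$ is bounded and uniformly continuous. For $(\varsigma,\xi')\in\R^N\setminus\{0\}$ consider the operator
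\[
\mathcal A(\varsigma,\xi')=\lambda+i\varsigma+|\xi'|^2D-L
\]
in $X$. We use the following standard fact \cite[Chapter 3]{KP}, \cite{Sa}. A second order ordinary differential operator with constant invertible leading matrix, whose other coefficients have limits at $\pm\infty$, is Fredholm if the symbols of both limiting operators are invertible at all real frequencies.

After conjugation by $\omega_1$, the limiting symbols of $L-|\xi'|^2D$ are $M(\xi)$ and $f'(u_-)-|\xi|^2D+ic\xi_1I$. By (H1) and (H2), $\mathcal A+\lambda'$ is therefore Fredholm for every $\lambda'\ge0$. It is invertible for large $\lambda'$, so $\mathcal A$ has index zero. By (H3), $\mathcal A$ is invertible.

Put $W(t,x')=e^{-\lambda t}w(t,\cdot,x')$. By Schauder estimates, $W$, $W_t$, $LW$ and the first two derivatives of $W$ in $x'$ are bounded continuous functions with values in $X$. They satisfy $(\partial_t+\lambda-D\Delta_{x'}-L)W=0$.

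Let $\psi\in C_c^\infty(\R^N\setminus\{0\})$. The operator valued function $\psi\mathcal A^{-1}$ is smooth and compactly supported, so its inverse Fourier transform is a Schwartz function. Convolving the equation with it gives $\check\psi*W=0$. Thus, for each $x_1$, the Fourier transform of $W$ in $(t,x')$ is supported at the origin. Being bounded, $W$ does not depend on $(t,x')$. Then $LW=\lambda W$, and $W=0$ by (H3).
\end{proof}

\begin{lemma}\label{ancient}
If $w$ solves \eqref{lin} for $t\le0$ and $\omega_1w$ is bounded, then $w=0$.
\end{lemma}

\begin{proof}
Suppose that $w\not\equiv0$, and continue $w$ to $t>0$. By Gronwall's inequality, $\sup_x\omega_1|w|$ grows at most exponentially. The function
\[
K(t)=\sup\{\omega_{1/2}|w(t',x)|:\ t'\le t,\ x\in\R^N\}
\]
is continuous and nondecreasing, and $K(0)>0$. By Lemma \ref{half},
\begin{equation}\label{Kbound}
\omega_1|w(t,x)|\le CK(t).
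\end{equation}
Let $\lambda=\limsup_{t\to\infty}t^{-1}\log K(t)\in[0,\infty)$.

\textbf{Step 1.} We find times $t_n\to\infty$ such that
\begin{equation}\label{peak}
K(t_n+t)\le K(t_n)e^{\lambda t+|t|/n}\quad\text{for }t\ge-t_n.
\end{equation}
This is the classical selection of P\'olya peaks. Put $\phi(t)=\log K(t)-\lambda t$, so that $\limsup\phi(t)/t=0$. Choose $\tau\ge2n$ such that $\phi(\tau)\ge-\tau/(8n)$ and $\phi\le\tau/(8n)$ on $[0,\tau]$. The function $\phi(t)-|t-\tau|/n$ attains its maximum over $[0,\infty)$ at some $t_n$. Its values on $[0,\tau/2]$ are smaller than $\phi(\tau)$, so $t_n\ge n$. The triangle inequality gives \eqref{peak}.

\textbf{Step 2.} We pass to a limit. Choose $t_n'\le t_n$ and $x_n=(z_n,x_n')$ with
\[
\omega_{1/2}(z_n)|w(t_n',x_n)|\ge K(t_n)/2.
\]
By \eqref{Kbound}, $z_n$ is bounded above. Since $K$ is nondecreasing, \eqref{Kbound} and \eqref{peak} show that $w_n(t,x)=w(t_n'+t,x_1,x_n'+x')/K(t_n)$ satisfies
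\[
\omega_1|w_n|\le Ce^{\lambda t+|t|/n}\quad\text{for }t\ge-t_n.
\]
If a subsequence of $z_n$ is bounded, parabolic estimates give a nonzero limit that contradicts Lemma \ref{entire}. If $z_n\to-\infty$, we translate by $z_ne_1$ as well and obtain a nonzero limit that contradicts \eqref{wake}.
\end{proof}

\subsection{The nonlinear equation}

\begin{proposition}\label{rigid}
There is $\eps_0>0$ such that the following holds for bounded solutions of
\begin{equation}\label{moving}
u_t=D\Delta u+c\partial_1u+f(u),\qquad t\le0,\ x\in\R^N.
\end{equation}
\begin{enumerate}
\item If $\omega_{3/4}|u-U|\le\eps_0$ and $\omega_1(u-U)$ is bounded, then $u\equiv U$.
\item If $|u-u_-|\le\eps_0$, then $u\equiv u_-$.
\end{enumerate}
\end{proposition}

In (1), the bound on $\omega_1(u-U)$ need not be small. This is essential in Section 4.

\begin{proof}
For (2), Duhamel's formula and \eqref{wake} give $\sup|u-u_-|\le C\sup|u-u_-|^2$.

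If (1) fails for every $\eps_0$, there are solutions $u_n$ such that $w_n=u_n-U\not\equiv0$, each $\omega_1w_n$ is bounded, and $\sup\omega_{3/4}|w_n|\to0$. The function $w_n$ solves the equation of Lemma \ref{half} with
\[
B_n=\int_0^1f'(U+\varsigma w_n)\,d\varsigma.
\]
These matrices satisfy the assumptions of that lemma with $B_0$ independent of $n$, and $B_n\to f'(U)$ uniformly. Hence $\omega_1|w_n|\le CK_n$, where $K_n=\sup\omega_{1/2}|w_n|>0$.

Choose a point $(t_n,z_n,x_n')$ at which $\omega_{1/2}|w_n|\ge K_n/2$. Then $z_n$ is bounded above. If a subsequence of $z_n$ is bounded, the functions $w_n(t_n+t,x_1,x_n'+x')/K_n$ converge along a further subsequence to a nonzero solution of \eqref{lin} on $t\le0$ with $\omega_1w$ bounded. This contradicts Lemma \ref{ancient}. If $z_n\to-\infty$, we contradict \eqref{wake} as before.
\end{proof}

\section{Precise propagation profile}

Fix $h_0$. In this section $\eps\le1$ is small and $T$ is large. Constants may depend on $h_0$, but not on $\eps$, $T$ or the solution.

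\subsection{Formula for $c_N$}

We first explain \eqref{frame} in the manner of \cite[Section 4.1]{CCTZ}. This paragraph is only motivation. In the radial linearized equation, freeze $(N-1)/|x|$ at a value $\kappa$. A multiple of $e^{-\eta(|x|-c(\kappa)t)}$ is then a solution if $\eta c(\kappa)$ is an eigenvalue of $(\eta^2-\kappa\eta)D+A$. By \eqref{b}, $c'(0)=-b$. Taking $\kappa=(N-1)/(ct)$, we see that curvature lowers the speed by $b(N-1)/(ct)$. Absorption at the front lowers it by a further $3/(2\eta t)$, as on the line. The two effects are compensated when
\[
c_N=\frac{b(N-1)}c+\frac3{2\eta}=\frac{N+2}{2\eta}.
\]
For a scalar equation with diffusivity $d$, the first term is the coefficient $d(N-1)/c$ that appears as a limit in \cite[Proposition 1.5]{CCTZ}. The exact form of this cancellation is \eqref{cancel} below.

We now define the scalar model. For $t>s$, let $\pi_{t,s}(\theta,\cdot)$ be the probability density on $\Sp$ proportional to
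\[
\exp\Big(-\frac{\eta c\,st}{2(t-s)}|\theta-\vartheta|^2\Big),
\]
and let $\Pi_{t,s}$ be the averaging operator with this kernel. Let $Q(\tau)$ be the heat semigroup on $z>0$ with the Dirichlet kernel $\Gamma^\circ(\tau,z,z')$. On functions of $(z,\theta)\in[0,\infty)\times\Sp$ with values in $\R^m$, define
\[
H(t,s)=(t/s)^{3/2}\,Q(t-s)\,\Pi_{t,s}\,P,\qquad
\|\phi\|_s=\sup_{z,\theta}s^{-1/2}e^{z/\sqrt s}|\phi(z,\theta)|.
\]
Put $g(t,z)=ze^{-z^2/(4at)}p$. Since $t^{-3/2}g$ solves the Dirichlet heat equation, every scalar function $\alpha(\theta)$ satisfies
\begin{equation}\label{dipole}
H(t,s)\big[\alpha\,g(s,\cdot)\big]=(\Pi_{t,s}\alpha)\,g(t,\cdot).
\end{equation}

Let $T_j=2^jT$ for $j\ge0$. For $t\ge2T_j$, choose $n\ge j$ with $2T_n\le t<4T_n$ and set
\[
H_j(t)=H(t,T_n)H(T_n,T_{n-1})\cdots H(T_{j+1},T_j)=(t/T_j)^{3/2}Q(t-T_j)\,\Pi_j(t)\,P,
\]
where $\Pi_j(t)$ is the corresponding product of averaging operators.

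\begin{lemma}\label{model}
For $t\ge2T_j$,
\begin{equation}\label{Hbound}
|H_j(t)\phi|\le Cz\|\phi\|_{T_j},\qquad \|H_j(t)\phi\|_t\le C\|\phi\|_{T_j}.
\end{equation}
If $\alpha$ is Lipschitz on $\Sp$, then $\|\Pi_j(t)\alpha-\alpha\|_\infty\le CT_j^{-1/2}\Lip\alpha$. If $\alpha$ is continuous, then $\Pi_j(t)\alpha$ converges uniformly as $t\to\infty$.
\end{lemma}

\begin{proof}
Write $s=T_j$. Since $t/2\le t-s\le t$, \eqref{dirichlet} gives
\[
\Gamma^\circ(t-s,z,z')\le Czz't^{-3/2}e^{-6(z-z')/(5\sqrt t)}.
\]
As $6/(5\sqrt2)<1$, we have
\[
\int_0^\infty z'e^{6z'/(5\sqrt t)}\sqrt s\,e^{-z'/\sqrt s}\,dz'\le Cs^{3/2}.
\]
Hence $|H_j(t)\phi|\le Cze^{-6z/(5\sqrt t)}\|\phi\|_s$, which implies \eqref{Hbound}.

Each $\Pi_{t',s'}$ is a contraction in the supremum norm, and $\|\Pi_{t',s'}\alpha-\alpha\|_\infty\le Cs'^{-1/2}\Lip\alpha$. A telescoping sum gives the second assertion. The operators commute, because their kernels depend only on $\theta\cdot\vartheta$. Thus, for $n\ge j$ and $t,t'\ge2T_n$,
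\[
\|\Pi_j(t)\alpha-\Pi_j(t')\alpha\|_\infty\le\|\Pi_n(t)\alpha-\Pi_n(t')\alpha\|_\infty\le CT_n^{-1/2}\Lip\alpha.
\]
This proves convergence for Lipschitz $\alpha$. The continuous case follows by density.
\end{proof}

\subsection{Rough bounds}

Let $u$ be the maximal solution with a datum satisfying \eqref{data}, and define
\[
\mathcal B(t)=\sup_{z\ge-R(t),\ \theta\in\Sp}\omega_{3/4}(z-h_0(\theta))\,\big|u(t,(R(t)+z)\theta)-U(z-h_0(\theta))\big|.
\]
Since $|f(u)|\le C|u|$ for bounded $u$, Gronwall's inequality shows that $\sup_xe^{\eta|x|}|u(t,x)|$ is locally bounded on the interval of existence. Hence $\mathcal B$ is continuous. By \eqref{data},
\[
\mathcal B(T)\le C(\eps+T^{-1})<\eps_0.
\]
Let $[T,t_1)$ be the largest interval on which $u$ exists and $\mathcal B<\eps_0$. A bounded solution can be continued, so either $t_1=\infty$ or $\mathcal B(t_1)=\eps_0$. On $[T,t_1)$,
\begin{equation}\label{apriori}
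|u|\le Ce^{-3\eta z_+/4},\qquad|\nabla u|\le C\big(1+(t-T)^{-1/2}\big).
\end{equation}

We study the weighted leading edge
\[
v(t,z,\theta)=\chi(z)e^{\eta z}u(t,(R(t)+z)\theta),\qquad z\ge0.
\]
With $\alpha_0=e^{\eta h_0}$, (H2) and \eqref{data} give
\begin{equation}\label{v0}
|v(T,z,\theta)-\alpha_0(\theta)g(T,z)|\le C(1+\eps z)e^{-2z/\sqrt T}.
\end{equation}
Put $\tau_0=\max\{1,64/\eta^2\}$. Gronwall's inequality for $u$, in the supremum norm with weight $e^{\eta z_+}/(1+z_+)$, gives
\begin{equation}\label{short}
|v(t,z,\theta)|\le C(1+z)\quad\text{for }T\le t\le T+\tau_0,\ t<t_1.
\end{equation}

The next lemma applies the planar reflection identity along a single ray. The curvature of the front enters only through a factor $e^{-\eta q}\le1$.

\begin{lemma}\label{ray}
Let $T\le s<t<t_1$, $t\le4s$, and $\tau=t-s$. For $z\ge0$ and $\theta\in\Sp$,
\begin{equation}\label{repr}
\begin{aligned}
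v(t,z,\theta)={}&\Big(\frac ts\Big)^{\eta c_N}\int_0^\infty\!\!\int_{\Sp}E^\circ(\tau,z,y)\,e^{-\eta q}\,v(s,z',\vartheta)\,\rho^{N-1}\,d\vartheta\,dz'\\
&+O(e^{-z/\sqrt t}).
\end{aligned}
\end{equation}
Here $\theta^\perp$ is identified isometrically with $\R^{N-1}$, $y'$ is the projection of $\rho\vartheta$ on $\theta^\perp$, and
\[
\rho=R(s)+z',\qquad q=\tfrac12\rho|\theta-\vartheta|^2,\qquad y_1=z'-q+c_N\log(t/s).
\]
\end{lemma}

\begin{proof}
Let $\tilde u(t',x)=\chi(|x|-R(t'))u(t',x)$ and $\tilde F=\tilde u_{t'}-D\Delta\tilde u-A\tilde u$. The function $\tilde F$ consists of $\chi(f(u)-Au)$ and of terms that contain derivatives of $\chi$. With $z'=|x|-R(t')$, \eqref{apriori} gives
\[
|\tilde F(t',x)|\le C\big(1+(t'-s)^{-1/2}\big)e^{-3\eta z'/2}\,\mathbf 1_{\{z'\ge0\}}\quad\text{for }s<t'\le t.
\]
For $y=(y_1,y')\in\R\times\theta^\perp$, put
\[
x=\big(R(t)-c(t-t')+y_1\big)\theta+y',\qquad V(t',y)=e^{\eta y_1}\tilde u(t',x).
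\]
Then $V$ is a bounded solution of \eqref{edge} on $[s,t]$. With $q=|x|-x\cdot\theta\ge0$, we have
\[
y_1=z'-q+c_N\log(t/t'),
\]
and the last term is bounded because $t\le4s$. For $z'\ge0$ it follows that
\[
e^{\eta y_1}e^{-3\eta z'/2}\le Ce^{-\eta q-\eta z'/2}\le Ce^{-\eta|y_1|/2}.
\]
So Lemma \ref{reflect} applies with $K=C$, and its error term is $O(e^{-z/\sqrt t})$ for large $T$.

We have $V(t,ze_1)=v(t,z,\theta)$, and $|V(t,-ze_1)|\le Ce^{-\eta z}$ because $u$ is bounded. At time $s$ and at the point $x=\rho\vartheta$,
\[
V(s,y)=(t/s)^{\eta c_N}e^{-\eta q}v(s,z',\vartheta).
\]
Passing to polar coordinates gives \eqref{repr}.
\end{proof}

\subsection{Sharp bounds}

\begin{lemma}\label{window}
Let $T\le s$, $s+\tau_0\le t\le4s$, $t<t_1$ and $\tau=t-s$. If
\[
|v(s,z,\theta)|\le K(\sqrt\tau+z)e^{-z/\sqrt s},
\]
then
\[
|v(t)-H(t,s)v(s)|\le Ce^{-z/\sqrt t}+CK(1+z/\sqrt\tau)^2e^{-z/\sqrt s}.
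\]
\end{lemma}

\begin{proof}
We simplify the kernel in \eqref{repr}. Put $G(z,z')=\tau^{-1/2}e^{-2|z-z'|/\sqrt\tau}$.

\textbf{Step 1.} We replace $E^\circ(\tau,z,y)$ by $\Gamma^\circ(\tau,z,z')\Gamma'(\tau,y')P$. Since $|y_1-z'|\le C+q$, every $\tilde y$ between $y_1$ and $z'$ satisfies $|z\pm\tilde y|\ge|z-z'|-C-q$. We apply Lemma \ref{kernel} with $\sigma=4$, and then the mean value theorem to $\Gamma^\circ$. As $2/\sqrt\tau\le\eta/4$, this gives
\[
e^{-\eta q}\big|E^\circ(\tau,z,y)-\Gamma^\circ(\tau,z,z')\Gamma'(\tau,y')P\big|
\le C\tau^{-1/2}G(z,z')\,\frac{e^{-2|y'|/\sqrt\tau-\eta q/2}}{\tau^{(N-1)/2}}.
\]
On the hemisphere $\theta\cdot\vartheta\ge0$ we have $|y'|\ge\rho|\theta-\vartheta|/\sqrt2$. On the other hemisphere $q\ge\rho$. Therefore
\begin{equation}\label{angular}
\int_{\Sp}\tau^{-(N-1)/2}e^{-2|y'|/\sqrt\tau-\eta q/2}\rho^{N-1}\,d\vartheta\le C.
\end{equation}

\textbf{Step 2.} We show that $\mathcal K=\rho^{N-1}\Gamma'(\tau,y')e^{-\eta q}$ satisfies
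\begin{equation}\label{Kpi}
\int_{\Sp}\big|\mathcal K-(s/t)^{(N-1)/2}\pi_{t,s}(\theta,\vartheta)\big|\,d\vartheta\le C\ell,\qquad\ell:=\frac{z'+\log s}{s}.
\end{equation}
For $z'\ge s$ this follows from \eqref{angular}. Let $z'\le s$. Then $cs/2\le\rho\le Cs$ and $\rho=cs(1+O(\ell))$. Put $Y=s|\theta-\vartheta|/\sqrt\tau$. Using $|y'|^2=2\rho q-q^2$ and $4b=2c/\eta$, we compute
\begin{align*}
\eta q+\frac{|y'|^2}{4b\tau}
&=\Big(\frac{\eta\rho\tau}{2s^2}+\frac{\eta\rho^2}{2cs^2}\Big)Y^2-\frac{\eta\rho^2\tau}{8cs^4}Y^4\\
&=\frac{\eta ct}{2s}Y^2+O\big(\ell(Y^2+Y^4)\big).
\end{align*}
The main term is the exponent in the definition of $\pi_{t,s}$. On the hemisphere $\theta\cdot\vartheta\ge0$, both exponents are at least $Y^2/C$. On the other hemisphere, both kernels are exponentially small in $s$. Hence $\mathcal K$ differs by $O(\ell)$ in $L^1(\Sp)$ from
\[
(4\pi b\tau)^{-(N-1)/2}(cs)^{N-1}e^{-\eta ctY^2/(2s)}.
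\]
This function is a multiple of $\pi_{t,s}$. By Laplace's method, its integral is
\[
\Big(\frac{c^2s^2}{4\pi b\tau}\cdot\frac{2\pi\tau}{\eta cst}\Big)^{(N-1)/2}\big(1+O(1/s)\big)=\Big(\frac st\Big)^{(N-1)/2}\big(1+O(1/s)\big).
\]
This proves \eqref{Kpi}.

\textbf{Step 3.} We collect the terms. By the choice of $c_N$,
\begin{equation}\label{cancel}
(t/s)^{\eta c_N}(s/t)^{(N-1)/2}=(t/s)^{3/2}.
\end{equation}
So, after the two replacements, the integral term in \eqref{repr} is exactly $H(t,s)v(s)$. Since $\tau\le3s$, we have $\ell\le C\tau^{-1/2}(1+z'/\sqrt\tau)$. Also $|\Gamma^\circ(\tau,z,z')|\le CG(z,z')$. The total error of Steps 1 and 2 is therefore at most
\[
CK\int_0^\infty G(z,z')(1+z'/\sqrt\tau)^2e^{-z'/\sqrt s}\,dz'\le CK(1+z/\sqrt\tau)^2e^{-z/\sqrt s}.
\]
In the last inequality we used $1/\sqrt s\le\sqrt3/\sqrt\tau$ and $\sqrt3<2$.
\end{proof}

In the norm $\|\cdot\|_t$, the error made between times $s$ and $2s$ has size $s^{-1/2}$. These errors can be summed along dyadic times.

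\begin{lemma}\label{sharp}
For $2T_j\le t<t_1$,
\begin{equation}\label{late}
|v(t)-H_j(t)v(T_j)|\le C+CT_j^{-1/2}z.
\end{equation}
For $T+\tau_0\le t<t_1$,
\begin{equation}\label{slope}
|v(t,z,\theta)-\alpha_0(\theta)g(t,z)|\le C\Big(1+\frac z{\sqrt{t-T}}\Big)^2+C(\eps+T^{-1/2})z.
\end{equation}
In particular, $|v|\le C(1+z)^2$ for all $t\in[T,t_1)$.
\end{lemma}

\begin{proof}
If $2s\le t\le4s$, Lemma \ref{window} applies with $K=\|v(s)\|_s$ and gives
\begin{equation}\label{step}
|v(t)-H(t,s)v(s)|\le C(1+\|v(s)\|_s)e^{-z/\sqrt t}.
\end{equation}
Write $v_n=v(T_n)$ and $\mathcal E_n=v_n-H(T_n,T_{n-1})v_{n-1}$. Then
\[
\|\mathcal E_n\|_{T_n}\le CT_n^{-1/2}(1+\|v_{n-1}\|_{T_{n-1}}),\qquad
v_n=H_0(T_n)v_0+\sum_{i=1}^{n-1}H_i(T_n)\mathcal E_i+\mathcal E_n.
\]
By \eqref{v0}, $\|v_0\|_T\le C$. Since $\sum_iT_i^{-1/2}\le CT^{-1/2}$, \eqref{Hbound} and the discrete Gronwall inequality give
\[
\|v_n\|_{T_n}\le C,\qquad\|\mathcal E_n\|_{T_n}\le CT_n^{-1/2},
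\]
as long as $T_n<t_1$. For $2T_n\le t<4T_n$ and $j\le n$, \eqref{step} now yields
\[
v(t)=H_j(t)v_j+\sum_{i=j+1}^nH_i(t)\mathcal E_i+O(1).
\]
The first bound in \eqref{Hbound} proves \eqref{late}.

By \eqref{v0}, $\|v_0-\alpha_0g(T,\cdot)\|_T\le C(\eps+T^{-1/2})$. For $t\ge2T$, \eqref{slope} then follows from \eqref{late} with $j=0$, from \eqref{dipole} and from Lemma \ref{model}.

For $T+\tau_0\le t\le2T$, we apply Lemma \ref{window} with $s=T$ and $K=C$. Since $Q(\tau)(1+\eps z)\le1+\eps z$, \eqref{v0} and \eqref{dipole} give
\[
|H(t,T)v_0-(\Pi_{t,T}\alpha_0)g(t,\cdot)|\le C(1+\eps z).
\]
As $\|\Pi_{t,T}\alpha_0-\alpha_0\|_\infty\le CT^{-1/2}$, \eqref{slope} follows in this case too. The last assertion is a consequence of \eqref{slope} and \eqref{short}.
\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorem \ref{th1}]
We may assume that $\delta\le\eps_0/2$. It suffices to show that $\mathcal B\le\delta$ on $[T,t_1)$ when $\eps$ is small and $T$ is large, since this forces $t_1=\infty$.

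Suppose not. Then there are solutions $u_n$, with parameters $\eps^{(n)}\to0$ and $T^{(n)}\to\infty$, times $s_n\in[T^{(n)},t_1^{(n)})$ and points $x_n=(R(s_n)+z_n)\theta_n$ such that
\begin{equation}\label{bad}
\omega_{3/4}(z_n-h_0(\theta_n))\,|u_n(s_n,x_n)-U(z_n-h_0(\theta_n))|\ge\delta.
\end{equation}
By the last assertion of Lemma \ref{sharp}, $z_n$ is bounded above. Passing to a subsequence, we may assume that
\[
\theta_n\to\theta_*,\qquad s_n-T^{(n)}\to\tau_*\in[0,\infty],\qquad z_n\to z_*\in[-\infty,\infty).
\]

\textbf{Case 1: $z_*$ is finite.} Put $h=h_0(\theta_*)$ and identify $\theta_n^\perp$ with $\R^{N-1}$. The functions
\[
\hat u_n(t,y)=u_n\big(s_n+t,\ (R(s_n)+ct+h+y_1)\theta_n+y'\big)
\]
are uniformly bounded and solve the equation in \eqref{moving} for $T^{(n)}-s_n<t\le0$. Since $R(s_n)\to\infty$ and $R'(t)\to c$, the coordinates of the point at which $u_n$ is evaluated satisfy
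\[
z=y_1+h+o(1),\qquad\theta=\theta_*+o(1),
\]
locally uniformly in $(t,y)$.

If $\tau_*<\infty$, the initial values of $\hat u_n$ converge locally uniformly to $U$, by \eqref{data}. Gronwall's inequality with the weight $e^{-|y|}$ shows that $\hat u_n(0,\cdot)\to U$ locally uniformly. This contradicts \eqref{bad}.

If $\tau_*=\infty$, a subsequence converges locally uniformly to a solution $\hat u$ of \eqref{moving} with $\omega_{3/4}|\hat u-U|\le\eps_0$. Passing to the limit in \eqref{slope} gives
\[
|e^{\eta(y_1+h)}\hat u-e^{\eta h}(y_1+h)p|\le C\quad\text{for }y_1+h\ge1.
\]
By (H2), $\omega_1(\hat u-U)$ is bounded. Proposition \ref{rigid}(1) gives $\hat u\equiv U$, which contradicts \eqref{bad}.

\textbf{Case 2: $z_*=-\infty$.} We use $\hat u_n(t,y)=u_n(s_n+t,x_n+cte_1+y)$ instead. If $\tau_*<\infty$, the initial values converge locally uniformly to $u_-$, and so does $\hat u_n(0,\cdot)$. If $\tau_*=\infty$, every limit solves \eqref{moving} and stays within $\eps_0$ of $u_-$, so it equals $u_-$ by Proposition \ref{rigid}(2). Both conclusions contradict \eqref{bad}.
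\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
We again take $\delta\le\eps_0/2$. Fix a solution as in Theorem \ref{th1}, so that $t_1=\infty$ and $\mathcal B\le\eps_0/2$.

\textbf{Step 1.} We show that the slope of the leading edge converges. Fix $j$. As $t\to\infty$,
\[
(t/T_j)^{3/2}\,\Gamma^\circ(t-T_j,z,z')\to\frac{zz'}{2\sqrt\pi\,(aT_j)^{3/2}},
\]
and by \eqref{dirichlet} the left side is at most $CT_j^{-3/2}zz'$. The function
\[
\psi_j(\theta)=\frac1{2\sqrt\pi\,(aT_j)^{3/2}}\int_0^\infty z'\,p^*\cdot v(T_j,z',\theta)\,dz'
\]
is continuous. By Lemma \ref{model}, $\Pi_j(t)\psi_j$ converges uniformly to a continuous function $\alpha^{(j)}$. By dominated convergence, $H_j(t)v(T_j)\to\alpha^{(j)}(\theta)zp$, uniformly for bounded $z$ and all $\theta$. So \eqref{late} gives, for every $Z>0$,
\[
\limsup_{t\to\infty}\ \sup_{0\le z\le Z,\ \theta\in\Sp}|v(t,z,\theta)-\alpha^{(j)}(\theta)zp|\le C+CT_j^{-1/2}Z.
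\]
Compare two indices $i$ and $j$ at $z=Z$, divide by $Z$ and let $Z\to\infty$. We obtain
\[
\|\alpha^{(i)}-\alpha^{(j)}\|_\infty\le C(T_i^{-1/2}+T_j^{-1/2}).
\]
Hence $\alpha^{(j)}$ converges uniformly to a continuous function $\alpha_\infty$, and
\begin{equation}\label{final}
\limsup_{t\to\infty}\ \sup_{0\le z\le Z,\ \theta\in\Sp}|v(t,z,\theta)-\alpha_\infty(\theta)zp|\le C,
\end{equation}
with $C$ independent of $Z$. The same comparison with \eqref{slope} gives $\|\alpha_\infty-\alpha_0\|_\infty\le C(\eps+T^{-1/2})$.

\textbf{Step 2.} We identify the profile. For small $\eps$ and large $T$, the function $h_\infty=\eta^{-1}\log\alpha_\infty$ is well defined and continuous, and
\[
\|h_\infty-h_0\|_\infty\le C(\eps+T^{-1/2})\le\delta.
\]
Define $\mathcal B_\infty$ like $\mathcal B$, with $h_\infty$ in place of $h_0$. Note that $\sup\omega_{3/4}|U(\cdot-h)-U|\to0$ as $h\to0$. After decreasing $\eps$ and increasing $T_*$, we therefore have $\mathcal B_\infty\le\eps_0$ for all $t\ge T$.

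Suppose that $\mathcal B_\infty(t)$ does not tend to $0$. Then \eqref{bad} holds with $u_n=u$, with $h_\infty$ in place of $h_0$, with some positive number in place of $\delta$, and with $s_n\to\infty$. We repeat the preceding proof in the case $\tau_*=\infty$, taking $h=h_\infty(\theta_*)$. That argument uses only the continuity of the shift.

In Case 1, \eqref{final} replaces \eqref{slope} and shows that $\omega_1(\hat u-U)$ is bounded, because $\alpha_\infty(\theta_*)=e^{\eta h}$. Case 2 is unchanged. In both cases Proposition \ref{rigid} gives a contradiction. Thus $\mathcal B_\infty(t)\to0$, which implies the theorem.
\end{proof}

\section{Proofs of Proposition \ref{robust} and Corollary \ref{pp}}

The persistence of pulled fronts on the line is known \cite{AS,Av}. We give the argument because we also need the transverse conditions.

\begin{proof}[Proof of Proposition \ref{robust}]
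\textbf{Step 1.} We verify (H1). Let $\Lambda_\mu(\zeta)$ be the simple eigenvalue of $\zeta D+f_\mu'(0)$ that continues $\Lambda_0(\eta^2)=c\eta$. The expansion in (H1) says that
\[
\Lambda_0(\nu^2)-c\nu=a(\nu-\eta)^2+O(|\nu-\eta|^3).
\]
Thus $\Lambda_0(\nu^2)/\nu$ has a nondegenerate local minimum $c$ at $\nu=\eta$. For small $\mu$, $\Lambda_\mu(\nu^2)/\nu$ has a nondegenerate local minimum $c_\mu$ at a nearby point $\eta_\mu$. With these values, \eqref{b} holds with a uniform remainder. This gives the sign condition in (H1) for small $|\xi|$. For the other $\xi$ it follows from compactness and parabolicity. The state $u_-$ and its stability persist in the same way.

\textbf{Step 2.} We construct the front. Write the profile equation as a first order system in $\R^{2m}$.

For $\lambda\ge0$, the polynomial $\det(\nu^2D+c\nu I+f_0'(u_-)-\lambda I)$ has no purely imaginary root $\nu$. For large $\lambda$ it has $m$ roots on each side of the imaginary axis. So $u_-$ is hyperbolic, with an unstable manifold of dimension $m$.

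At the state $0$ we make the same count for $\lambda>0$, relative to the line $\re\nu=-\eta$. As $\lambda\downarrow0$, exactly two roots reach this line. They are $-\eta\pm\sqrt{\lambda/a}+O(\lambda)$, and they merge into a Jordan block with eigenvector $(p,-\eta p)$. Hence exactly $m+1$ exponents have real part at most $-\eta$. For small $\gamma>0$, the orbits that decay faster than $e^{-(\eta-\gamma)z}$ form a strong stable manifold of dimension $m+1$.

Both manifolds depend on $\mu$ in a $C^1$ manner. By variation of constants, an orbit in the strong stable manifold satisfies
\[
e^{\eta_\mu z}U(z)=\beta zp_\mu+O(1),
\]
where $\beta$ depends continuously on the orbit and on $\mu$. Tangent solutions have an expansion of the same form.

Let $\mu=0$. A vector tangent to both manifolds gives a solution of $L\varphi=0$ that is bounded at $-\infty$ and satisfies $e^{\eta z}\varphi=\beta zp+O(1)$. The function $U'$ is such a solution, with $\beta=-\eta$. By (H3), $\varphi+(\beta/\eta)U'=0$. So the tangent spaces meet in a line, and the intersection is transverse.

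The intersection therefore persists. It gives fronts $U_\mu$ with $\beta$ close to $1$, such that $U_\mu\to U$ uniformly and $|U_\mu|\le Ce^{-3\eta_\mu z_+/4}$. After rescaling $p_\mu$, we have (H2).

\textbf{Step 3.} We verify (H3). Suppose that it fails for $\mu_n\to0$, with $k_n$, $\lambda_n$ and $\varphi_n$. The real or the imaginary part of
\[
e^{\lambda_nt+i\sqrt{k_n}x_2}\varphi_n(x_1)
\]
is then a nonzero solution $w_n$ of the perturbed equation \eqref{lin}, and $(1+e^{\eta_{\mu_n}x_1})w_n$ is bounded for $t\le0$. Lemmas \ref{kernel}--\ref{half} do not use (H3), and by Steps 1 and 2 their constants are uniform in $n$. Normalizing $w_n$ as in the proof of Proposition \ref{rigid}, we obtain a nonzero limit. It contradicts either Lemma \ref{ancient} or \eqref{wake} for $\mu=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{pp}]
By Proposition \ref{robust}, it suffices to check the hypotheses for $\mu_1=\mu_2=0$. The values $c=2$ and $\eta=1$ do not change with $\mu$, because $f_\mu'(0)$ is triangular and $\Lambda_\mu(\zeta)=\zeta+1$.

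For $\mu=0$, the matrix $M(\xi)$ is diagonal. Its first entry is $-|\xi|^2$. Its second entry has real part $d-2-r-d|\xi|^2<0$. So (H1) holds with $a=1$.

Take $U=(U_1,0)$, where $U_1>0$ is the Fisher--KPP front of speed $2$. After a translation, $e^zU_1(z)=z+O(1)$ as $z\to+\infty$; see for instance \cite{NRR}. Also $u_-=(1,0)$ and $f'(u_-)=\operatorname{diag}(-1,-r)$. So (H2) holds.

Let $\varphi=(\varphi_1,\varphi_2)$ be as in (H3). The component $\varphi_2$ solves an equation with constant coefficients, is bounded on $\R$, and tends to $0$ at $+\infty$. Hence it vanishes. The function $\psi=e^z\varphi_1$ is bounded, decays exponentially at $-\infty$, and solves
\[
\psi''-2U_1\psi=(\lambda+k)\psi.
\]
At $+\infty$, $\psi$ decays exponentially if $\lambda+k\ne0$, and $\psi'\to0$ in every case. Multiplying by $\bar\psi$, integrating and taking real parts, we get
\[
\int_\R\big(|\psi'|^2+2U_1|\psi|^2+\re(\lambda+k)|\psi|^2\big)\,dz=0.
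\]
Thus $\psi=0$, and (H3) holds.
\end{proof}

\end{document}
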